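# A Quasi-Polynomial Approximation Scheme for Selling Linearly Correlated Items

Claude

*Autonomous unpublished manuscript*

## Abstract

We consider a seller with $n$ items and $m$ independent buyers, where each buyer's values for the items are linear combinations of independent random features. Bateni, Dehghani, Hajiaghayi, and Seddighin introduced this model. For one additive buyer, they gave a $12$-approximation of the optimal revenue for common base-value distributions and a logarithmic approximation for identically distributed features.

We show that a $1-\varepsilon$ fraction of the optimal revenue can be obtained in quasi-polynomial time for every linear correlation with finitely supported features. The result holds for any number of buyers and any downward-closed feasibility constraint with a welfare oracle. The mechanism is exactly Bayesian incentive compatible, and we assume nothing about the shape or range of the distributions. The general reduction from revenue to welfare of Cai, Daskalakis, and Weinberg takes exponential time on these instances.

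The main step shows that the seller gains almost nothing from dropping all incentive constraints except those between a type and quasi-polynomially many random perturbations of it. We prove this with reverse hypercontractivity, which takes the place of the core decomposition lemma.

## 1 Introduction

Consider a seller who offers $n$ items to $m$ buyers and knows the distributions of their values. Which mechanism maximizes her expected revenue? If the possible types of every buyer can be listed, a nearly optimal mechanism can be found by linear programming, provided that she can maximize welfare [9]. Natural distributions, however, have exponentially many types. Already for one additive buyer with independent values, exact optimization is #P-hard [16].

Much of the literature therefore assumes that items are independent and settles for a constant fraction of the optimal revenue. Independence is a strong assumption, since a buyer who values one camera highly is likely to value similar cameras highly. It also cannot simply be removed. With two arbitrarily correlated items, no menu of bounded size guarantees a positive fraction of the optimal revenue [8, 21]. With many items, a constant approximation for a general correlated distribution may need exponentially many samples [18].

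Bateni et al. [5] proposed a model between these extremes. A buyer has independent values $w_1,\dots,w_l$ for $l$ features, and his vector of item values is $\sum_f w_fM_f$, where $M_f$ is a known nonnegative vector. Independent items and the common base-value distributions of Chawla, Malec, and Sivan [15] are special cases. Bateni et al. obtained guarantees for two subclasses of the model, which leaves the following question.

* *How much of the optimal revenue can a seller obtain under an arbitrary linear correlation, without enumerating the buyers' types?*

We show that in quasi-polynomial time she can obtain all but an arbitrarily small constant fraction of it.

## 2 Related Work

For one additive buyer with independent items, Babaioff, Immorlica, Lucier, and Weinberg [3] prove that the better of selling separately and selling the grand bundle is a $6$-approximation. Their proof builds on the core decomposition of Li and Yao [25]. Huang [23] recently improved the factor to $2.645$. For many buyers and one copy of each item, Yao [32] and Cai and Zhao [13] obtain constant factors for additive and XOS valuations. Cai, Oikonomou, and Zhao [12] compute such mechanisms in polynomial time, and they single out structured distributions beyond independence as a further challenge.

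Less is known for correlated items. Besides the factor $12$ for common base values, Bateni et al. [5] prove a factor $O(\log k)$ when the features are identically distributed and each item depends on $k$ of them. For Markov random fields, the known factors grow with the strength of the dependence [11, 26].

Approximation schemes have required either explicit type spaces or special settings. Cai, Daskalakis, and Weinberg [9] reduce revenue to welfare under general constraints, in time polynomial in the number of types. The interim approaches of [1, 6] also have variables for every type. Other schemes use symmetry or monotone hazard rates [10, 17].

The closest result to ours is the quasi-polynomial scheme of Kothari, Mohan, Schvartzman, Singla, and Weinberg [24] for a single unit-demand buyer with independent items. They ask for subexponential schemes for an additive buyer and for several buyers. We know of no earlier subexponential approximation scheme for general linear correlations, even with one additive buyer.

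Several of our tools come from earlier work.

* Discounting prices to repair approximate incentives is a standard device, attributed to Nisan in [4].
* Very large values are treated separately in [2, 24].
* Fees charged on top of production costs appear in [14].
* Hiding a report among sampled replicas is due to Hartline, Kleinberg, and Malekian [22]. It is combined with online learning of dual variables in [19].
* Lemma 5.1 was suggested by Talagrand's convex distance inequality [31].

## 3 Results and Techniques

We allow each feature to contribute an arbitrary nonnegative random vector, which includes the contribution $w_fM_f$ of the linear model. Let $S$ be the sum of the support sizes of all features of all buyers. The number of types can be exponential in $S$.

**Theorem 3.1.** *Consider $m$ independent buyers and $n$ items, where each buyer's value vector is a sum of independent, nonnegative, finitely supported random vectors. Let the feasible allocations form a downward-closed family with a welfare oracle. For every $\varepsilon\in(0,1/2)$ there is a randomized mechanism that is Bayesian incentive compatible and ex post individually rational, and whose expected revenue is at least $(1-\varepsilon)\mathsf{Rev}$. It can be constructed and run in time*
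$$\exp\Big(\big(\varepsilon^{-1}\log (2mnS)\big)^{O(1/\varepsilon^2)}\Big)\cdot\mathrm{poly}(\text{input length}).$$

Here $\mathsf{Rev}$ is the optimal revenue of all randomized Bayesian incentive compatible and interim individually rational mechanisms.

**Corollary 3.1.** *With one copy of each item, revenue maximization under linear correlations has a quasi-polynomial approximation scheme for any number of additive, unit-demand, or weighted matroid-rank buyers.*

Indeed, a mechanism may give each buyer only the best independent subset of his bundle, according to his report. This preserves truthful values and makes no misreport more attractive. The welfare oracle is then matroid intersection.

For independent items, the corollary gives the subexponential schemes for additive and unit-demand buyers asked for in [24]. We do not treat general subadditive valuations, and we leave open whether the running time can be made polynomial.

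The proof has three parts.

First, we relax incentive compatibility. A *noisy copy* of a type redraws each feature with a small probability. We require only that the outcome of a type is unattractive to quasi-polynomially many of its noisy copies. We then show that the utility function in this relaxation can be taken to be a polynomial of polylogarithmic degree, which makes the relaxation solvable.

Second, we round the relaxation to a menu. An allocation may be tailored to thousands of small features of one type, and we must bound its appeal to all other types. Reverse hypercontractivity implies that a noisy copy of almost any type has a noticeable chance of landing in any given set that is not too rare. Moreover, it does so while keeping almost all the value of the small features. This lets us price allocations using quasi-polynomially many groups of types.

Third, the rounding remains valid when the seller has a convex production cost. We round the buyers one at a time, and the cost is the externality that a buyer imposes on the others.

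Two intermediate results may be useful elsewhere.

* Up to a small relative change in prices and a constant shift, the utility from any menu is determined, for almost every type, by polylogarithmically many of its features (proof of Lemma 6.2).
* Truthful interim rules that are nearly feasible on average can be implemented with exact incentives and exact feasibility, using only samples (Lemma 7.3).

## 4 Preliminaries

An allocation is a matrix $o=(o_1,\dots,o_m)\in\{0,1\}^{m\times n}$. A buyer $i$ with value vector $v$ who pays $p$ has utility $v\cdot o_i-p$. Let $\mathcal P$ be the convex hull of the downward-closed family of feasible allocations, and let $X_i$ be its projection to buyer $i$. We delete the buyer-item pairs that are never feasible, so $\mathcal P$ contains all unit vectors.

The welfare oracle maximizes a nonnegative linear function over $\mathcal P$. By downward closure it handles arbitrary signs as well. We can therefore solve linear programs whose variables lie in copies of $\mathcal P$, and implement any point of $\mathcal P$ as a lottery [20]. We assume that we can sample from explicit rational distributions.

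**Definition 4.1.** In a *feature distribution*, a buyer has independent features, each taking one of finitely many values called *atoms*. Different features have different atoms. Atom $a$ has a probability $q_a>0$ and a vector $z_a\ge0$. A *type* $\tau$ is a set containing one atom of each feature. For a set $T$ of atoms we write $v(T)=\sum_{a\in T}z_a$, and the value vector of $\tau$ is $v(\tau)$.

We use the following terms.

* A *rule* $o$ maps type profiles to $\mathcal P$, possibly at random. Its *interim allocation* $\bar o_i(\tau)$ is the expectation of $o_i$ when buyer $i$ has type $\tau$.
* A mechanism is *Bayesian incentive compatible* (BIC) if reporting truthfully maximizes each buyer's expected utility when the others report truthfully.
* A *menu* is a compact set of options $(x,p)$ with $x\in X_i$ and $p\ge0$, including $(0,0)$. A buyer *chooses* an option that maximizes his utility.
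* For a nonnegative vector $z$ of buyer $i$, we write $\|z\|=\max_{x\in X_i}z\cdot x$.

We scale the values so that $\max_aq_a\|z_a\|=1$. Offering the best allocation for a maximizing atom $a$ at price $\|z_a\|$ earns at least $1$. Hence
$$\mathsf{Rev}\ge1,\qquad \sum_i\mathbb E\|v(\tau_i)\|\le S. \tag{4.1}$$

**Parameters.** It suffices to obtain revenue $(1-O(\varepsilon))\mathsf{Rev}$ when $1/\varepsilon\ge10$ is an integer. Put
$$\theta=1-\varepsilon,\quad \eta=\varepsilon^2,\quad \lambda=\frac{\theta}{1+8\varepsilon},\quad \zeta=\frac{\varepsilon^3}{m},\quad \delta=\frac{\varepsilon}{2mn},\quad L_0=\frac{4S}{\delta^2}.$$
Let $H_t=(nSL_0/\varepsilon^2)(nS^2/\varepsilon^2)^t$. The mechanism draws $t$ uniformly from $\{0,\dots,1/\varepsilon-1\}$ and sets
$$H=H_t,\quad V=nSH,\quad H'=H_{t+1}=\frac{SV}{\varepsilon^2},\quad M=\frac{SV}{\varepsilon^3},$$
$$L=L_0+\frac{2V}{\varepsilon}+M,\quad \bar c=mnL+M,\quad Z=\frac{4(\bar c+V/\varepsilon)}{\zeta}.$$
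For fixed $\varepsilon$, all these numbers are polynomially bounded in $mnS$. We call a quantity *quasi-polynomial* if it is bounded by the exponential factor in Theorem 3.1, and a computation *efficient* if it meets that theorem's time bound.

A *noisy copy* $\sigma$ of $\tau$ is obtained by redrawing each feature independently with probability $\eta$. If $\tau$ is a random type, so is $\sigma$. We use three known results.

**Theorem 4.1** (Mossel, Oleszkiewicz, and Sen [28])**.** *Let $f\ge0$ be a function on types and let $g(\tau)=\mathbb E[f(\sigma)\mid\tau]$. If $q<p<1$ and $1-\eta\le(1-p)/(1-q)$, then $(\mathbb E g^q)^{1/q}\ge(\mathbb Ef^p)^{1/p}$.*

**Theorem 4.2** (Mansour [27]; see also [29, Chapter 4])**.** *Under the uniform distribution on the Boolean cube, a DNF of width $w$ has Fourier weight at most $\beta$ above degree $O(w\log(2/\beta))$.*

**Theorem 4.3** (online gradient ascent; see [30])**.** *Let $\mathcal C\subseteq[-D,D]^D$ be compact and convex. Let $w^t$ be the point of $\mathcal C$ nearest to $R^{-1/2}\sum_{t'<t}g^{t'}$, where the vectors $g^t\in[-D,D]^D$ are arbitrary. Then*
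$$\max_{w\in\mathcal C}\frac1R\sum_{t=1}^Rg^t\cdot(w-w^t)=O(D^3/\sqrt R).$$

The bound is unaffected if each $w^t\in\mathcal C$ is computed only to within distance $1/R$.

## 5 The Core Exchange Technique

In this section and the next we fix one buyer, drop his index, and assume that $\|v(\tau)\|_1\le V$ for every type. Section 8 removes this assumption.

The usual core decomposition separates small values from large ones by fixed thresholds. Our separation depends on the allocation. Given an integer $k_0\ge1$, we use the following notation.

* $J=2/\eta+1$ is the top level.
* $k_j=k_0K^j$, where $K=\lceil10\eta^{-3}\ln Z\rceil$.
* $\gamma_j=Z^{-4k_j}$ and $\kappa=\gamma_J^{4/\eta}/2$.
* $\mathsf{Core}_j(\tau,x)$ is the sum of the numbers $z_a\cdot x$ over $a\in\tau$, omitting the $k_j$ largest.

A *family of level $j$* consists of at most $Z^{2k_j}$ sets of types. Each set has a *root*, which is a set of at most $k_j$ atoms contained in all its members. A *list* is a subfamily that includes every set of probability at least $2\gamma_j$ and no set of probability less than $\gamma_j$.

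**Lemma 5.1.** *Fix a family and a list for each level $j\le J$. Outside a set of probability $Z^{-k_0}$, every type $\tau$ has the following properties, in which case we call it* typical.

1. *Every set in the families that contains $\tau$ is listed.*
2. *Let $A$ be a listed set of level $j$ with root $T$, and let $x\in X$. With probability at least $\kappa$, a noisy copy $\sigma$ of $\tau$ satisfies*
$$\sigma\in A\quad\text{and}\quad v(\sigma\setminus T)\cdot x\ge(1-2\eta)\,\mathsf{Core}_{j+1}(\tau,x).$$

**Proof.** Fix a listed set $A$ of level $j$ with root $T$, and let $g(\tau)=\Pr[\sigma\in A\mid\tau]$. Theorem 4.1 with $p=-q=\eta/2$ gives
$$\mathbb Eg^{-\eta/2}\le1/\Pr[A]\le1/\gamma_j.$$
By Markov's inequality, $g(\tau)\ge\gamma_j^{4/\eta}$ outside a set of probability $\gamma_j$. This exceptional set does not depend on $x$.

Fix a type $\tau$ outside it and any $x\in X$. Let $y_1\ge y_2\ge\cdots$ be the numbers $z_a\cdot x$ for $a\in\tau\setminus T$, followed by zeros, and let $k=k_{j+1}-k_j$. Consider the event that every prefix of $t>k$ of these atoms keeps at least $(1-2\eta)t$ of them in $\sigma$. By Hoeffding's inequality and the choice of $K$, this event fails with probability at most
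$$Se^{-2\eta^2k}\le\gamma_j^{4/\eta}/2.$$
When it holds, summation by parts gives
$$v(\sigma\setminus T)\cdot x\ge(1-2\eta)\sum_{t>k}t(y_t-y_{t+1})\ge(1-2\eta)\sum_{t>k}y_t\ge(1-2\eta)\mathsf{Core}_{j+1}(\tau,x).$$
Thus the event in property 2 has probability at least $\gamma_j^{4/\eta}/2\ge\kappa$.

A listed set of level $j$ excludes types of probability at most $\gamma_j$. An unlisted set excludes its own members, of probability less than $2\gamma_j$. The total is at most $\sum_j2Z^{-2k_j}\le Z^{-k_0}$. ∎

A *grid function* $u$ maps types to multiples of $\zeta$ in $[0,V]$. Its *classes of level $j$* are the sets
$$(T,\alpha)=\{\sigma: T\subseteq\sigma,\ u(\sigma)=\alpha\},\qquad |T|\le k_j.$$
There are at most $Z^{k_j}$ choices of $T$ and $Z$ choices of $\alpha$, so the classes form a family. Fix lists $\mathcal L_0,\dots,\mathcal L_J$ for these families. They are nested, because $\gamma_j\ge2\gamma_{j+1}$.

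Let $u_0$ be the least $\alpha$ with $(\emptyset,\alpha)\in\mathcal L_0$. It exists because some value of $u$ has probability at least $1/Z$. Define the convex functions
$$\pi_j(x)=u_0+\max_{(T,\alpha)\in\mathcal L_j}\big(v(T)\cdot x-\alpha\big)\ \ge0.$$
Finally, let $Q(\tau,x)$ be the largest number that $v(\sigma)\cdot x-u(\sigma)$ reaches or exceeds with probability at least $\kappa$, where $\sigma$ is a noisy copy of $\tau$.

**Lemma 5.2.** *For every typical $\tau$ and every $x\in X$, the following hold.*

*(a) $u(\tau)\ge u_0$, and $v(\tau)\cdot x-u(\tau)+u_0\le\pi_j(x)+\mathsf{Core}_j(\tau,x)$ for all $j\le J$.*

*(b) For some $1\le j\le J$, we have $\pi_j(x)+\mathsf{Core}_{j-1}(\tau,x)\le(1+4\eta)\big(Q(\tau,x)+u_0\big)$.*

**Proof.** The class $(T,u(\tau))$ lies in $\mathcal L_j$ whenever $T\subseteq\tau$ and $|T|\le k_j$. For (a), take $T=\emptyset$, and then take $T$ to be the $k_j$ atoms of $\tau$ with the largest values at $x$.

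For (b), write $C_j=\mathsf{Core}_j(\tau,x)$ and $Q'=Q(\tau,x)+u_0$. Apply Lemma 5.1 to the class that attains $\pi_j(x)$. This gives $Q'\ge\pi_j(x)+(1-2\eta)C_{j+1}$, and so
$$\pi_j(x)+C_{j+1}\le Q'/(1-2\eta)\qquad\text{for all } j\le J.$$
In particular $C_1\le Q'/(1-2\eta)$. The $1/\eta$ differences $C_{j-1}-C_{j+1}$ for $j=2,4,\dots,2/\eta$ sum to at most $C_1$, so one of them is at most $\eta C_1$. For that $j$,
$$\pi_j(x)+C_{j-1}\le\frac{1+\eta}{1-2\eta}Q'\le(1+4\eta)Q'.\qquad∎$$

## 6 A Single Buyer

Let $\kappa$ be the value obtained from $k_0=1$, and let $N=\lceil\kappa^{-1}\ln(V/\zeta)\rceil$. This number is quasi-polynomial. For a real function $u$ on types and $y\in[0,1]^n$, define
$$P^u(\tau,y)=\mathbb E\max\Big\{0,\ \max_{1\le t\le N}\big(v(\sigma_t)\cdot y-u(\sigma_t)\big)\Big\},$$
where $\sigma_1,\dots,\sigma_N$ are independent noisy copies of $\tau$. If each type $\sigma$ is promised utility $u(\sigma)$, this is the expected price needed to keep the copies from wanting $y$. The *score* of giving $y$ to $\tau$ is
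$$r^u(\tau,y)=\frac1\varepsilon\Big(v(\tau)\cdot y-\max\{u(\tau),0\}-\theta P^u(\tau,y)\Big).$$
The score is jointly concave in $(u,y)$, and it is $(2V/\varepsilon)$-Lipschitz in $y$ for the $\ell_1$ norm.

We show that a low-degree function $u$ achieves a score close to the revenue of any given menu. We then show that any score can be turned into revenue.

### 6.1 Low-Degree Utilities

A *polynomial of degree $d$* is a function $u(\tau)=\sum_{T\subseteq\tau,\,|T|\le d}U_T$ with real coefficients $U_T$. The next lemma transfers Theorem 4.2 to our setting by the two-sample device of Blais, O'Donnell, and Wimmer [7].

**Lemma 6.1.** *Let $f(\tau)$ indicate that $\tau$ contains a member of a given collection of sets of at most $w$ atoms. There is a polynomial $f'$ of degree $d=O(w\log(2/\beta))$, with coefficients bounded by $2^d$ in absolute value, such that $\mathbb E|f-f'|\le\beta$.*

**Proof.** Let $f=\sum_If_I$ be the orthogonal (Efron–Stein) decomposition over sets $I$ of features [29, Chapter 8]. Each $f_I$ depends only on $I$ and satisfies $|f_I|\le2^{|I|}$.

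Draw two independent types, and use one uniform bit per feature to select between them. As a function of these bits, $f$ is a DNF $g$ of width at most $w$. The expected noise stability of $g$ at correlation $t$ is
$$\sum_I\Big(\frac{1+t}2\Big)^{|I|}\,\mathbb Ef_I^2.$$
Comparing coefficients of powers of $t$, the expected Fourier weight of $g$ above degree $d/2$ equals
$$\sum_I\Pr\big[\mathrm{Bin}(|I|,\tfrac12)>d/2\big]\,\mathbb Ef_I^2\ \ge\ \frac12\sum_{|I|>d}\mathbb Ef_I^2.$$
By Theorem 4.2 this weight is at most $\beta^2/2$ for a suitable $d=O(w\log(2/\beta))$. Take $f'=\sum_{|I|\le d}f_I$. ∎

**Lemma 6.2.** *There is a degree $d$, depending only on the parameters, such that $Z^d$ is quasi-polynomial and the following holds. Take any menu, let $u^*(\tau)$ be the utility of the choice of $\tau$, and assign any option $(x(\tau),p(\tau))$ of the menu to each type. Then some polynomial $u'$ of degree $d$, with coefficients bounded by $2^dV$, satisfies*
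$$\mathbb E\,r^{u'}(\tau,x(\tau))\ge(1-4\varepsilon)\mathbb Ep(\tau)-\frac1\varepsilon\mathbb E\big[u^*(\tau)-v(\tau)\cdot x(\tau)+p(\tau)\big]-\frac{5\zeta}\varepsilon.$$

**Proof.** Let $u$ be $u^*$ rounded up to a grid function, and put $\beta=\zeta/(V(N+1))$. Apply Section 5 to $u$ with the least $k_0$ for which $Z^{-k_0}\le\beta$. The number $N$ stays as defined above.

Let $U_j(T)$ be the least $\alpha$ with $(T,\alpha)\in\mathcal L_j$, if there is one. Define
$$\tilde u(\tau)=\max\{U_j(T): j\le J,\ T\subseteq\tau,\ U_j(T)\text{ exists}\}-u_0.$$
This is a grid function, since $U_0(\emptyset)=u_0$. By property 1 of Lemma 5.1, every typical $\tau$ satisfies $\tilde u(\tau)\le u(\tau)-u_0$.

Let $(x,p)$ be an option and let $\sigma$ be typical. No type gets more than its value of $u$ from this option, so $Q(\sigma,x)\le p$. Take $j$ from Lemma 5.2(b), and let $T$ consist of the $k_j$ most valuable atoms of $\sigma$ at $x$. Then $\pi_j(x)\ge v(T)\cdot x-\tilde u(\sigma)$, and therefore
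$$v(\sigma)\cdot x-\tilde u(\sigma)\le\pi_j(x)+\mathsf{Core}_j(\sigma,x)\le(1+4\eta)(p+u_0).$$

Suppose that $\tau$ and its $N$ noisy copies are all typical, and let $(x,p)$ be the option assigned to $\tau$. Since $1-\theta(1+4\eta)\ge\varepsilon(1-4\varepsilon)$, the two bounds on $\tilde u$ give
$$v(\tau)\cdot x-\tilde u(\tau)-\theta\max\Big\{0,\max_t\big(v(\sigma_t)\cdot x-\tilde u(\sigma_t)\big)\Big\}\ge\big(v(\tau)\cdot x-p-u^*(\tau)\big)-\zeta+\varepsilon(1-4\varepsilon)p.$$
The remaining event has probability at most $(N+1)\beta$, and on it the inequality fails by at most $3V$. This costs at most $3\zeta$ in expectation.

Finally, write $\tilde u=\zeta\sum_{t=1}^{V/\zeta}\mathbf 1[\tilde u\ge t\zeta]$. Lemma 6.1 applies to each indicator with $w=k_J$. It yields a polynomial $u'$ of degree $d=O(k_J\log(2/\beta))$ with $\mathbb E|u'-\tilde u|\le V\beta$. Replacing $\tilde u$ by $u'$ changes the expected left side by at most $(N+1)V\beta=\zeta$. Dividing by $\varepsilon$ proves the inequality.

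Both $k_0$ and $\log(1/\beta)$ are $K^{O(J)}$. Hence $d=K^{O(J)}$, and $Z^d$ is quasi-polynomial. ∎

### 6.2 From Scores to Prices

**Lemma 6.3.** *Let $u$ be a grid function, and let $c:X\to[0,\bar c]$ be convex and piecewise linear with $c(0)=0$. There is a random menu, in which every option $(x,p)$ has $p\ge\varepsilon c(x)$, such that the choice $(\hat x,\hat p)$ of an independent random type $\tau$ satisfies*
$$\mathbb E[\hat p-c(\hat x)]\ge\mathbb E\max_{y\in X}\big(\lambda r^u(\tau,y)-c(y)\big)-O(\zeta/\varepsilon^2).$$
*If $u$ can be evaluated efficiently and $c$ is given by a linear program, then the menu and the choices can be computed efficiently.*

**Proof.** Apply Section 5 to $u$ with $k_0=1$. Put
$$\vartheta=\frac\theta{1+8\eta},\qquad\mu=1-\frac\vartheta{1-2\eta}.$$
Then $\mu\ge\varepsilon$, $1-\vartheta\ge\varepsilon$, and $\vartheta\varepsilon/(1-\vartheta)=\lambda$. For $1\le j\le J$ and $T\subseteq\tau$ with $|T|\le k_{j-1}$, define
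$$\Pi_{j,T}(\tau,x)=\frac{\pi_j(x)+v(\tau\setminus T)\cdot x}{1-2\eta},$$
$$G_{j,T}(\tau)=\max_{x\in X}\Big(v(\tau)\cdot x-\vartheta\Pi_{j,T}(\tau,x)-(1-\vartheta)c(x)\Big)\in[-V,V].$$
The expression being maximized equals $\mu\,v(\tau\setminus T)\cdot x+\varphi_{j,T}(x)$, where
$$\varphi_{j,T}(x)=v(T)\cdot x-\frac{\vartheta\pi_j(x)}{1-2\eta}-(1-\vartheta)c(x).$$
The function $\varphi_{j,T}$ is concave and does not depend on $\tau$.

*The menu.* For a multiple $g$ of $\zeta$ in $[-V,V]$, the *cell* $(j,T,g)$ is the set of types $\sigma\supseteq T$ with $G_{j,T}(\sigma)\in(g-\zeta,g]$. The cells with first entry $j$ form a family of level $j-1$. Fix lists for these families as well. For a listed cell define the convex function
$$B_{j,T,g}(x)=\pi_j(x)+\frac{g-\varphi_{j,T}(x)}{\mu(1-2\eta)}.$$
Every member $\sigma$ of the cell satisfies
$$\mu\,v(\sigma\setminus T)\cdot x\le g-\varphi_{j,T}(x)\qquad\text{for all }x\in X. \tag{6.1}$$
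In particular $B_{j,T,g}\ge0$. For each listed cell, the menu offers every $x\in X$ at the price
$$\vartheta B_{j,T,g}(x)+(1-\vartheta)c(x).$$
We call $B_{j,T,g}(x)$ the *base price* of the option. The option $(0,0)$ has base price $0$.

Let $\tau$ be typical for both the classes and the cells.

*No option is too attractive at its base price.* Take any listed cell $(j,T,g)$ and any $x\in X$. By Lemma 5.1, the cell has a member $\sigma$ with $v(\sigma\setminus T)\cdot x\ge(1-2\eta)\mathsf{Core}_j(\tau,x)$. Lemma 5.2(a) and (6.1) now give
$$v(\tau)\cdot x-B_{j,T,g}(x)\le u(\tau)-u_0. \tag{6.2}$$
The same bound holds for the option $(0,0)$, because $u(\tau)\ge u_0$.

*Some option is attractive at its actual price.* Fix $y\in X$. Take $j$ from Lemma 5.2(b), and let $T$ consist of the $k_{j-1}$ most valuable atoms of $\tau$ at $y$. Since $(1+4\eta)/(1-2\eta)\le1+8\eta$,
$$\vartheta\Pi_{j,T}(\tau,y)\le\theta\big(Q(\tau,y)+u_0\big).$$
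The choice of $N$ gives $P^u(\tau,y)\ge Q(\tau,y)-\zeta$. Together with $u_0\ge0$, this implies
$$G_{j,T}(\tau)-u(\tau)+u_0\ge\varepsilon r^u(\tau,y)-(1-\vartheta)c(y)-\zeta. \tag{6.3}$$
The cell $(j,T,g)$ that contains $\tau$ is listed. Let $x$ attain $G_{j,T}(\tau)$. Then $g-\varphi_{j,T}(x)\le\mu\,v(\tau\setminus T)\cdot x+\zeta$, and so
$$B_{j,T,g}(x)\le\Pi_{j,T}(\tau,x)+2\zeta/\varepsilon.$$
Buying $x$ from this cell gives $\tau$ utility at least $G_{j,T}(\tau)-2\zeta/\varepsilon$.

*The profit.* Let $\hat B$ be the base price of the option that $\tau$ chooses. By (6.2), his utility is
$$v(\tau)\cdot\hat x-\hat B+(1-\vartheta)\big(\hat B-c(\hat x)\big)\le u(\tau)-u_0+(1-\vartheta)\big(\hat B-c(\hat x)\big).$$
Comparing this with the lower bound on his utility and using (6.3), we obtain
$$\hat p-c(\hat x)=\vartheta\big(\hat B-c(\hat x)\big)\ge\lambda r^u(\tau,y)-c(y)-3\zeta/\varepsilon^2 \tag{6.4}$$
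for every $y\in X$.

*Computing the menu.* Draw one sample of $\mathrm{poly}(1/\gamma_J)$ types, and list each class of level $j$ whose frequency is at least $1.5\gamma_j$. Do the same for the cells with a second sample. By Hoeffding's inequality, each step produces valid lists with probability at least $1-1/Z$.

Even when a step fails, the lists of classes are nested, $u_0$ exists, and listed cells are nonempty. So the menu is always defined, and its prices are at least $\varepsilon c(x)$.

The probability of an invalid list or an atypical $\tau$ is at most $4/Z$. In that event (6.4) fails by at most $\bar c+V/\varepsilon$, which costs at most $\zeta$ in expectation. Evaluating $G_{j,T}$ and choosing within a cell are both linear programs, and there are quasi-polynomially many cells. ∎

## 7 Multiple Buyers

A *plan* for buyer $i$ is a map $x_i$ from his types to $[0,1]^n$. We store it as a procedure that can be evaluated efficiently at any type. The *infeasibility* of a profile $x$ of plans is
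$$\Delta(x)=\min_{\text{rules }o}\ \sum_i\mathbb E\|x_i(\tau_i)-\bar o_i(\tau_i)\|_1.$$

### 7.1 Rounding One Buyer at a Time

We use the following *bidding process*, which lasts $R$ rounds for a perfect square $R$. Before round $t$, the history determines a rule $o^t$. For each participating buyer $j$, it also determines a plan $x^t_j$ and a bid $b_j^t(\tau)\in[-L,L]^n$ for every type $\tau$.

In round $t$ we draw a fresh profile $\tau^t$ and fresh coins for $o^t$. The bid of each type $\tau$ follows Theorem 4.3 with the vector
$$g_j^t(\tau)=x_j^t(\tau)-o_j^t(\tau,\tau^t_{-j}).$$
We store only the random draws and the bids of the drawn types. To evaluate a bid at another type, we replay that type's updates against the stored data. This takes at most $R$ evaluations of the rules.

We write $\operatorname{avg}_t$ for an average over the rounds. We write $\mathsf{err}$ for any term of the form $A/\sqrt R$, where $A$ is quasi-polynomial and independent of $R$. We choose a quasi-polynomial $R$ that makes every such term below at most $\zeta$. Expectations include the random types at which plans and bids are evaluated.

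**Lemma 7.1.** *For every participating buyer $j$,*
$$L\,\mathbb E\big\|\operatorname{avg}_t(x_j^t-\bar o_j^t)\big\|_1\le\operatorname{avg}_t\mathbb E\big[b_j^t\cdot(x_j^t-\bar o_j^t)\big]+\mathsf{err}.$$

**Proof.** Fix a type. Theorem 4.3 gives
$$L\|\operatorname{avg}_tg_j^t\|_1\le\operatorname{avg}_tb_j^t\cdot g_j^t+\mathsf{err}.$$
Given the history, $b_j^t$ is fixed and $g_j^t$ has mean $x_j^t-\bar o_j^t$. The deviations from these means are bounded martingale differences, so their average has expected $\ell_1$ norm at most $n/\sqrt R$. Take expectations. ∎

A *penalty* is a function $h\ge0$ that is an explicit maximum of affine functions, vanishes at $0$, is at most $M$ on $X_i$, and is $M$-Lipschitz for the $\ell_1$ norm. Penalties will protect the revenue from very large values.

**Lemma 7.2.** *Suppose that $\|v(\tau)\|_1\le V$ for all types of buyer $i$. Let $x$ be a profile of plans, let $u$ be an efficiently computable grid function, and let $h$ be a penalty. Put $F(\tau,y)=\lambda r^u(\tau,y)-h(y)$. We can efficiently construct $R$ random menus, with prices at least $\varepsilon h$, such that the average $(x_i'(\tau),p_i(\tau))$ of the choices of $\tau$ from these menus satisfies*
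$$\mathbb E\big[p_i(\tau)-L\Delta(x'_i,x_{-i})\big]\ge\mathbb EF(\tau,x_i(\tau))-L\Delta(x)-O(\zeta/\varepsilon^2).$$
*Once the menus are constructed, evaluating $x_i'$ does not call any other plan.*

**Proof.** Run the bidding process for the buyers $j\ne i$ with the fixed plans $x_j$. The rule $o^t$ is defined as follows.

Place the input types $\tau_{-i}$ at a uniformly random position among $R-1$ fresh profiles of the other buyers. Call the resulting profiles $\omega^1,\dots,\omega^R$. For $y\in X_i$, let
$$W(y)=\max\Big\{\frac1R\sum_{k}\sum_{j\ne i}b_j^t(\omega^k_j)\cdot a_j^k\ :\ a^1,\dots,a^R\in\mathcal P,\ \frac1R\sum_ka^k_i=y\Big\}.$$
The function $W$ is concave, and downward closure gives $0\le W(y)\le W(0)\le mnL$. Apply Lemma 6.3 with the cost
$$c(y)=W(0)-W(y)+h(y).$$
Let buyer $i$ choose $(\hat x,\hat p^t)$, and take $a^1,\dots,a^R$ attaining $W(\hat x)$. These steps do not look at the position of the input. The rule outputs the allocation $a^k$ at that position.

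Condition on the history. When the input is random, the profiles $\omega^k$ are independent and identically distributed, and the position is independent of them. Hence
$$\mathbb EW(\hat x)=\sum_{j\ne i}\mathbb E[b_j^t\cdot\bar o^t_j].$$

Let $o^*$ be a deterministic rule attaining $\Delta(x)$. In Lemma 6.3, compare with the allocation $y=\frac1R\sum_ko_i^*(\tau_i,\omega^k)$. It satisfies
$$\mathbb EW(y)\ge\sum_{j\ne i}\mathbb E[b_j^t\cdot\bar o_j^*],\qquad \mathbb E\|y-\bar o_i^*(\tau_i)\|_1\le n/\sqrt R.$$
Since $h\ge0$ and $F$ is $L$-Lipschitz, the lemma gives
$$\mathbb E\hat p^t+\sum_{j\ne i}\mathbb E[b_j^t\cdot\bar o_j^t]\ge\mathbb EF(\tau_i,\bar o^*_i(\tau_i))+\sum_{j\ne i}\mathbb E[b_j^t\cdot\bar o_j^*]-O(\zeta/\varepsilon^2).$$
Replacing each $\bar o_j^*$ on the right by $x_j$, including $j=i$, loses at most $L\Delta(x)$. Therefore
$$\mathbb E\hat p^t-\sum_{j\ne i}\mathbb E\big[b_j^t\cdot(x_j-\bar o_j^t)\big]\ge\mathbb EF(\tau_i,x_i(\tau_i))-L\Delta(x)-O(\zeta/\varepsilon^2). \tag{7.1}$$

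Output the menus that arise from the actual draws of the $R$ rounds. Each is described by explicit data, so evaluating it calls no plan. Given the history, the allocation that a fixed type $\tau$ chooses in round $t$ has mean $\bar o_i^t(\tau)$. Thus $\mathbb Ep_i=\operatorname{avg}_t\mathbb E\hat p^t$, and the martingale bound gives
$$\mathbb E\|x_i'-\operatorname{avg}_t\bar o_i^t\|_1\le n/\sqrt R.$$
Now bound $\Delta(x_i',x_{-i})$ using the average of the rules $o^t$. Averaging (7.1) over $t$ and applying Lemma 7.1 completes the proof. ∎

The numbers in this process stay short. In the linear programs that produce allocations, bids occur only in the objective, and we take vertex solutions. So the bit length of an allocation does not depend on that of the bids.

### 7.2 Exact Implementation

The next lemma does not need bounded values.

**Lemma 7.3.** *Suppose that, for every $i$, the pair $(x_i(\tau),p_i(\tau))$ is an efficiently computable choice of $\tau$ from a fixed menu. Then there is an efficient BIC and ex post individually rational mechanism with revenue at least*
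$$\theta\Big(\sum_i\mathbb Ep_i-L_0\Delta(x)-\varepsilon\Big).$$

**Proof.** Let $\ell$ be the least prime that is at least $(mnL_0/\varepsilon)^2$. A *point* is a pair $(i,k)\in[m]\times\mathbb Z_\ell$. For $\alpha,\beta\in\mathbb Z_\ell$, a *line* consists of the points $(i,\alpha i+\beta)$ for $i\in[m]$. Each point lies on $\ell$ lines. Two points of different buyers share exactly one line, and two points of the same buyer share none.

A *table* assigns a target in $X_i$ to each point $(i,k)$. A *schedule* assigns an element of $\mathcal P$ to each line. The *error* at $(i,k)$ is the $\ell_\infty$ distance between its target and buyer $i$'s average allocation on the lines through it. Let $e$ be the least possible maximum error of a schedule.

Call a point *active* if some schedule has error at most $\delta$ at all other points. This can be decided by a linear program, and it does not depend on the point's own target.

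If some point is active, then $e\le\delta+1/\ell\le2\delta$. Indeed, on the lines through that point we may give it its target and give the other buyers nothing. This changes every other average by at most $1/\ell$.

If $e\le2\delta$, some schedule gives every point exactly $\theta$ times its target on average. To see this, replace each allocation $o$ of an optimal schedule by $\theta(o+2\delta\mathbf 1)$. This lies in $\mathcal P$ because $2\delta mn=\varepsilon$. Then decrease coordinates as needed.

*The mechanism.*

1. Choose a uniformly random line and place the reports on its points. Fill the other points with independent sampled types.
2. Give a point of buyer $i$ with type $\tau$ the target $x_i(\tau)$.
3. If no point is active, allocate nothing. Otherwise compute, from the table alone, a schedule that meets $\theta$ times every target.
4. Implement the allocation of the chosen line, excluding the buyers whose points are inactive.
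5. Charge a buyer who reported $\tau$ the fraction $p_i(\tau)/(v(\tau)\cdot x_i(\tau))$ of his reported value for the items he receives, where $0/0=0$.

The fraction in the last step is at most $1$, so the mechanism is ex post individually rational.

Suppose that the other buyers are truthful. Given the table and buyer $i$'s point, the chosen line is uniform among the lines through that point. So if the point is active, the report $\tau$ yields expected allocation $\theta x_i(\tau)$ and expected payment $\theta p_i(\tau)$. Whether the point is active does not depend on the report. Hence the mechanism is BIC.

*The revenue.* All points are active when $e\le\delta$, so it suffices to bound $\Pr[e>\delta]$ under truthful reports. Apply a deterministic rule attaining $\Delta(x)$ to the types on each line. The lines through a point are otherwise disjoint, so they carry independent types of the other buyers. The expected sum of the errors at all points is therefore at most $\ell(\Delta(x)+mn/\sqrt\ell)$.

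Call a point *bad* if its error exceeds $\delta/2$, and let $\nu$ be the number of bad points. On each line that contains a bad point, give one bad point its target and give the other buyers nothing. Every point shares at most $\nu$ lines with other bad points. Thus the new schedule has error at most $\delta/2+\nu/\ell$ everywhere. Two applications of Markov's inequality give
$$\Pr[e>\delta]\le\frac4{\delta^2}\Big(\Delta(x)+\frac{mn}{\sqrt\ell}\Big).$$
The revenue is at least $\theta(1-\Pr[e>\delta])\sum_i\mathbb Ep_i$, and $\sum_i\mathbb Ep_i\le S$ by (4.1). The claim follows from the choices of $L_0$ and $\ell$. ∎

## 8 General Linear Correlations

### 8.1 Large Values

Call an atom *large* if $\|z_a\|>H$ and *huge* if $\|z_a\|>H'$. A type is *ordinary* if it has no large atom. Since $q_a\|z_a\|\le1$, the large atoms have total probability at most $S/H$, and the huge atoms have total probability at most $\varepsilon^2/V$.

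The *bounded instance* keeps all atoms and probabilities but replaces the vector of each large atom by $0$. Its values $v^\circ$ satisfy $\|v^\circ(\tau)\|_1\le V$. By independence of the features,
$$\sum_i\mathbb E\big[\|v^\circ(\tau_i)\|\cdot\mathbf 1[\tau_i\text{ is not ordinary}]\big]\le S^2/H\le\varepsilon^2. \tag{8.1}$$

Fix an optimal mechanism for the original instance, with interim allocations $x_i^*$ and interim payments $p_i^*$. These payments are nonnegative. Otherwise the smallest payment of some buyer is $-s<0$, every type of that buyer has utility at least $s$, and we could raise all his payments by $s$.

Let $\mathsf{Rev}_o$ be the revenue from ordinary types, and let $\mathsf{Rev}_h$ be the revenue from types with a huge atom. Every other type has its largest atom in the range $(H_t,H_{t+1}]$. These ranges are disjoint for different $t$, so over the random choice of $t$,
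$$\mathbb E[\mathsf{Rev}_o+\mathsf{Rev}_h]\ge(1-\varepsilon)\mathsf{Rev}. \tag{8.2}$$

The options sold to ordinary types may tempt buyers with huge atoms, so the two parts must be optimized together. Let $\mathcal K_i$ be the polytope of pairs $(s,\rho)$, with one coordinate $s_a\in[0,1]$ for each huge atom of buyer $i$, for which there are $y_a\in X_i$ and $p_a\ge0$ such that
$$z_a\cdot y_a-p_a+2V\ge\max\{z_a\cdot y_b-p_b,\ s_a\|z_a\|\}\quad\text{for all huge }a,b,\qquad 0\le\rho\le\sum_aq_ap_a. \tag{8.3}$$
These constraints imply $\rho\le2S$, and we can optimize over $\mathcal K_i$ efficiently. Each $s$ defines a penalty
$$h_s(x)=M\max\Big\{0,\ \max_{a\text{ huge}}\Big(\frac{z_a\cdot x}{\|z_a\|}-s_a\Big)\Big\},$$
which is jointly convex in $(s,x)$.

**Lemma 8.1.** *There are points $(s_i^*,\rho_i^*)\in\mathcal K_i$ such that $\sum_i\rho_i^*\ge\mathsf{Rev}_h$ and $h_{s_i^*}(x_i^*(\tau))=0$ for every ordinary $\tau$.*

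**Proof.** Let $(y_a,p_a)$ be the expectation of $(x_i^*(\tau),p_i^*(\tau))$ given $a\in\tau$, and let $\rho_i^*=\sum_aq_ap_a$. Let $s^*_a\|z_a\|$ be the maximum of $z_a\cdot x_i^*(\tau)$ over ordinary $\tau$. Only the first constraint of (8.3) needs checking.

Given $a\in\tau$, the buyer's expected utility is at most $z_a\cdot y_a-p_a+S$. By reporting a random type containing $b$, he would get at least $z_a\cdot y_b-p_b$. By reporting a suitable ordinary type, he would get at least $s^*_a\|z_a\|-V$, because ordinary types pay at most $V$. Incentive compatibility and $S\le V$ give the constraint. ∎

### 8.2 Solving the Relaxation

All scores in this subsection refer to the bounded instance.

**Lemma 8.2.** *We can efficiently compute random grid functions $u_i$, points $(s_i,\rho_i)\in\mathcal K_i$, and plans $y_i$ such that*
$$\mathbb E\Big[\sum_i\Big(\lambda r^{u_i}(\tau_i,y_i(\tau_i))-h_{s_i}(y_i(\tau_i))+\theta^2\rho_i\Big)-L\Delta(y)\Big]\ge(1-O(\varepsilon))(\mathsf{Rev}_o+\mathsf{Rev}_h)-O(\varepsilon).$$

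**Proof.** Let $w_i=(U,s,\rho)$ consist of a point of $\mathcal K_i$ and the coefficients of a degree-$d$ polynomial $u$, bounded as in Lemma 6.2. Define
$$\Phi_i(\tau,y,w_i)=\lambda r^u(\tau,y)-h_s(y)+\theta^2\rho.$$
This function is jointly concave in $(y,w_i)$. The dimension, the diameter of the domain, and the supergradients are all quasi-polynomial.

*A benchmark solution.* Let $y_i^*(\tau)=x_i^*(\tau)$ for ordinary types, and let $y_i^*(\tau)=0$ otherwise. By downward closure, $y^*$ is the interim allocation of a rule.

Apply Lemma 6.2 to the menu consisting of $(0,0)$ and the interim outcomes of the ordinary types. Assign each ordinary type its own outcome, which is its best option, and assign $(0,0)$ to the other types. By (8.1) and Lemma 8.1, there are $w_i^*$ with
$$\sum_i\mathbb E\Phi_i(\tau_i,y_i^*(\tau_i),w_i^*)\ge\lambda(1-4\varepsilon)\mathsf{Rev}_o+\theta^2\mathsf{Rev}_h-O(\varepsilon). \tag{8.4}$$

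*The algorithm.* Run the bidding process for all buyers, with plans $y_i^t$ and with the rule $o^t$ that maximizes $\sum_ib_i^t(\tau_i)\cdot o_i$ over $\mathcal P$.

In round $t$, also draw $N$ fresh noise patterns for each buyer. A pattern specifies which features are redrawn and what their new atoms are, so it can be applied to any type. Let $\Phi^t_i$ be $\Phi_i$ with the expectation in $P^u$ replaced by these patterns. Let $(\nabla_y^t(\tau),\nabla_w^t(\tau))$ be a joint supergradient of $\Phi^t_i(\tau,\cdot,\cdot)$ at $(y_i^t(\tau),w_i^t)$, selected by a fixed tie-breaking rule.

We make two more updates by Theorem 4.3.

* The point $y_i^t(\tau)\in[0,1]^n$ follows the vectors $\nabla_y^t(\tau)-b_i^t(\tau)$.
* The point $w_i^t$ follows the vectors $\nabla_w^t(\tau_i^t)$, taken at the drawn type.

We store $w_i^t$ and the patterns. The values $y^t_i(\tau)$ are evaluated by replay, together with the bids.

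*Analysis.* The patterns and $\tau_i^t$ are independent of the history. Concavity and the two regret bounds therefore give
$$\mathbb E\Phi_i(\tau_i,y_i^*,w_i^*)\le\operatorname{avg}_t\mathbb E\big[\Phi_i(\tau_i,y_i^t,w_i^t)+b_i^t\cdot(y_i^*-y_i^t)\big]+\mathsf{err}.$$
The rule $o^t$ maximizes the total bid on every profile, so
$$\sum_i\mathbb E[b_i^t\cdot y_i^*]\le\sum_i\mathbb E[b_i^t\cdot\bar o_i^t].$$
Let $y_i=\operatorname{avg}_ty_i^t$ and $w_i=\operatorname{avg}_tw_i^t$. Summing over the buyers, and using concavity and Lemma 7.1, we get
$$\sum_i\mathbb E\Phi_i(\tau_i,y_i^*,w_i^*)\le\mathbb E\Big[\sum_i\Phi_i(\tau_i,y_i,w_i)-L\Delta(y)\Big]+\mathsf{err}.$$

Finally, clip the values of each polynomial to $[0,V]$ and round them up to a grid function $u_i$. This does not increase $P^u$, because $v^\circ(\sigma)\cdot y\le V$. It increases $\max\{u,0\}$ by at most $\zeta$. The total score thus falls by at most $m\zeta/\varepsilon$, and (8.4) completes the proof. ∎

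### 8.3 The Mechanism

**Proof of Theorem 3.1.** Run Lemma 8.2. Then apply Lemma 7.2 in the bounded instance to buyers $1,\dots,m$ in turn, using $u_i$ and $h_{s_i}$. The infeasibility terms telescope, and the errors sum to $O(m\zeta/\varepsilon^2)=O(\varepsilon)$. We obtain plans $x_i$ and payments $p_i$ with
$$\mathbb E\Big[\sum_i\big(p_i(\tau_i)+\theta^2\rho_i\big)-L\Delta(x)\Big]\ge(1-O(\varepsilon))(\mathsf{Rev}_o+\mathsf{Rev}_h)-O(\varepsilon). \tag{8.5}$$

We now build a final menu for each buyer in the original instance. It has two kinds of options.

* Delete the options priced above $V$ from each of his $R$ menus. Offer every average of $R$ remaining options, one from each menu.
* Take pairs $(y_a,p_a)$ that witness (8.3) for $(s_i,\rho_i)$. Offer $(y_a,\theta p_a)$ whenever $\theta p_a>V$.

A choice from this menu can be computed efficiently by optimizing in each of the $R$ menus separately and comparing with the second kind of option.

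An ordinary type never pays more than $V$. Hence $(x_i(\tau),p_i(\tau))$ remains a best option for it, and we keep that choice. By (8.1), ordinary types pay at least $\sum_i\mathbb Ep_i-\varepsilon^2$ in total.

Now consider a type whose only large atom is a huge atom $a$. Its other atoms are worth at most $V$ on any allocation. An option of the first kind has $h_{s_i}(x)\le V/\varepsilon$, and hence
$$z_a\cdot x\le(s_a+\varepsilon^2/S)\|z_a\|.$$
Put $p'=0$ for such an option, and put $p'=p_b$ for the option $(y_b,\theta p_b)$. Every option then costs at least $\theta p'$. By (8.3), every option also satisfies
$$v(\tau)\cdot x-p'\le z_a\cdot y_a-p_a+3V+\varepsilon^2\|z_a\|/S.$$
If $(y_a,\theta p_a)$ is offered, it gives the buyer utility at least $z_a\cdot y_a-p_a+\varepsilon p_a$. His chosen option gives him at most $v(\tau)\cdot x-p'+\varepsilon p'$. Comparing the two shows that he pays at least
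$$\theta p_a-\frac{3V+\varepsilon^2\|z_a\|/S}{\varepsilon}.$$
If $(y_a,\theta p_a)$ is not offered, this bound is negative and holds trivially.

The types whose only large atom is $a$ have probability between $\theta q_a$ and $q_a$. Summing over the huge atoms, such types pay at least $\theta^2\sum_i\rho_i-4\varepsilon$. All other payments are nonnegative.

The final choices differ from $x$ only on types that are not ordinary. So their infeasibility is at most $\Delta(x)+nS/H$. Apply Lemma 7.3 to them. Since $L\ge L_0$ and $L_0nS/H\le\varepsilon^2$, inequalities (8.5), (8.2), and (4.1) show that the expected revenue is at least
$$(1-O(\varepsilon))\mathsf{Rev}-O(\varepsilon)\ge(1-O(\varepsilon))\mathsf{Rev}.$$

The menus are constructed before any report is read. By Lemma 7.3, the mechanism is BIC and ex post individually rational for every outcome of that construction. The construction consists of $m+1$ bidding processes, and no plan produced by one of them calls an earlier plan when it is evaluated. The total running time is therefore as claimed. ∎

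## References

[1] S. Alaei, H. Fu, N. Haghpanah, J. Hartline, and A. Malekian. Bayesian optimal auctions via multi- to single-agent reduction. EC, 2012.

[2] M. Babaioff, Y. A. Gonczarowski, and N. Nisan. The menu-size complexity of revenue approximation. STOC, 2017.

[3] M. Babaioff, N. Immorlica, B. Lucier, and S. M. Weinberg. A simple and approximately optimal mechanism for an additive buyer. FOCS, 2014.

[4] M.-F. Balcan, A. Blum, J. Hartline, and Y. Mansour. Mechanism design via machine learning. FOCS, 2005.

[5] M. Bateni, S. Dehghani, M. Hajiaghayi, and S. Seddighin. Revenue maximization for selling multiple correlated items. ESA, 2015. arXiv:1412.3187.

[6] K. Bhawalkar, M. Mertzanidis, D. Mohan, and A. Psomas. Mechanism design via the interim relaxation. arXiv:2407.12699, 2024.

[7] E. Blais, R. O'Donnell, and K. Wimmer. Polynomial regression under arbitrary product distributions. Machine Learning, 2010.

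[8] P. Briest, S. Chawla, R. Kleinberg, and S. M. Weinberg. Pricing randomized allocations. SODA, 2010.

[9] Y. Cai, C. Daskalakis, and S. M. Weinberg. Optimal multi-dimensional mechanism design: Reducing revenue to welfare maximization. FOCS, 2012.

[10] Y. Cai and Z. Huang. Simple and nearly optimal multi-item auctions. SODA, 2013.

[11] Y. Cai and A. Oikonomou. On simple mechanisms for dependent items. EC, 2021.

[12] Y. Cai, A. Oikonomou, and M. Zhao. Computing simple mechanisms: Lift-and-round over marginal reduced forms. STOC, 2022.

[13] Y. Cai and M. Zhao. Simple mechanisms for subadditive buyers via duality. STOC, 2017.

[14] Y. Cai and M. Zhao. Simple mechanisms for profit maximization in multi-item auctions. EC, 2019.

[15] S. Chawla, D. Malec, and B. Sivan. The power of randomness in Bayesian optimal mechanism design. EC, 2010.

[16] C. Daskalakis, A. Deckelbaum, and C. Tzamos. The complexity of optimal mechanism design. SODA, 2014.

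[17] C. Daskalakis and S. M. Weinberg. Symmetries and optimal multi-dimensional mechanism design. EC, 2012.

[18] S. Dughmi, L. Han, and N. Nisan. Sampling and representation complexity of revenue maximization. WINE, 2014.

[19] S. Dughmi, J. Hartline, R. Kleinberg, and R. Niazadeh. Bernoulli factories and black-box reductions in mechanism design. STOC, 2017.

[20] M. Grötschel, L. Lovász, and A. Schrijver. *Geometric Algorithms and Combinatorial Optimization.* Springer, 1988.

[21] S. Hart and N. Nisan. Selling multiple correlated goods: Revenue maximization and menu-size complexity. Journal of Economic Theory, 2019.

[22] J. Hartline, R. Kleinberg, and A. Malekian. Bayesian incentive compatibility via matchings. SODA, 2011.

[23] Y. Huang. A Bulow–Klemperer theorem for bundling and improved approximation bounds for simple auctions. arXiv:2610.24973, 2026.

[24] P. Kothari, D. Mohan, A. Schvartzman, S. Singla, and S. M. Weinberg. Approximation schemes for a unit-demand buyer with independent items via symmetries. FOCS, 2019.

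[25] X. Li and A. C.-C. Yao. On revenue maximization for selling multiple independently distributed items. PNAS, 2013.

[26] V. Livanos, K. Patton, and S. Singla. Improved mechanisms and prophet inequalities for graphical dependencies. EC, 2024.

[27] Y. Mansour. An $O(n^{\log\log n})$ learning algorithm for DNF under the uniform distribution. Journal of Computer and System Sciences, 1995.

[28] E. Mossel, K. Oleszkiewicz, and A. Sen. On reverse hypercontractivity. Geometric and Functional Analysis, 2013.

[29] R. O'Donnell. *Analysis of Boolean Functions.* Cambridge University Press, 2014.

[30] S. Shalev-Shwartz. Online learning and online convex optimization. Foundations and Trends in Machine Learning, 2012.

[31] M. Talagrand. Concentration of measure and isoperimetric inequalities in product spaces. Publications Mathématiques de l'IHÉS, 1995.

[32] A. C.-C. Yao. An $n$-to-1 bidder reduction for multi-item auctions and its applications. SODA, 2015.
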